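# Resolvent bounds and stability of Guderley's converging shock

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study radial perturbations of Guderley's self-similar converging shock for the compressible Euler equations in two and three dimensions. For every adiabatic exponent $1<\gamma\le3$, we prove nonlinear asymptotic stability up to finitely many directions. The perturbation may include a positive pressure in the gas ahead of the shock. In particular, unbounded focusing at Guderley's rate occurs in flows whose pressure is everywhere positive. We give a spectral condition under which there are no exceptional directions, and verify it for all $\gamma$ sufficiently close to $1$. For these exponents the implosion is stable with no further hypothesis.

The method adapts the high-frequency diagonalization used by Mascia and Zumbrun for relaxation shocks to a profile with both a discontinuity and a sonic point.

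## Section 1. Introduction

Cylindrically or spherically symmetric motion of an ideal gas is governed by
$$
\rho_t+r^{-m}(r^m\rho u)_r=0,\qquad u_t+uu_r+\rho^{-1}p_r=0,\qquad p_t+up_r+\gamma p\,r^{-m}(r^mu)_r=0,\tag{1.1}
$$
where $m=1$ or $2$ and $\gamma>1$. We consider a shock $r=R(t)$ moving inward with speed $U=-\dot R$ into gas at rest, of density $1$ and pressure $p_0\ge0$. The Rankine–Hugoniot conditions prescribe the state just behind it:
$$
\rho=\frac{(\gamma+1)U^2}{(\gamma-1)U^2+2\gamma p_0},\qquad u=-\frac{2(U^2-\gamma p_0)}{(\gamma+1)U},\qquad p=\frac{2U^2-(\gamma-1)p_0}{\gamma+1}.\tag{1.2}
$$

For $p_0=0$, Guderley [Gu] found self-similar solutions with $R=(1-\lambda t)^{1/\lambda}$, $\lambda>1$. Their velocity and pressure become infinite as the shock reaches the center. They are the standard model of shock focusing, and their use as such rests on positive answers to two questions.

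- Does the singularity survive a counterpressure $p_0>0$?
- Do nearby radial flows focus in the same way?

Both have a long history at the formal and numerical level. Radial perturbations were studied by Morawetz [Mo] and Brushlinskii–Kazhdan [BK], counterpressure corrections by Welsh [We], and piston-driven shocks by Van Dyke–Guttmann [VG]. The profiles were computed in detail by Lazarus [La].

Rigorous results are recent. Jang, Liu and Schrecker [JLS] proved existence of the profiles for $1<\gamma\le3$. Cialdea, Shkoller and Vicol [CSV] constructed shock-free data whose evolution eventually coincides exactly with Guderley's flow; the gas at the center then has zero pressure. Jenssen and Tsikkou [JT] drew attention to the role of this vanishing pressure, and gave continuous similarity flows that blow up with positive pressure. For smooth implosions, stability up to finitely many directions is due to Merle, Raphaël, Rodnianski and Szeftel [MRRS]; see also [BCG]. To our knowledge, neither question above has been answered rigorously for any $\gamma$.

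Here we answer the first for all $1<\gamma\le3$. We answer the second up to finitely many directions in the same range, and completely for $\gamma$ near $1$.

We follow the strategy of Mascia and Zumbrun [MZ] for relaxation shocks. The shock is tracked instantaneously. The linearized equations are diagonalized one order beyond their principal part, which isolates a damped transport part of the solution operator. The remainder is controlled by the point spectrum, and an energy estimate restores the derivatives lost in the nonlinear argument. In [MZ] all transport speeds are nonzero and damping comes from relaxation. In our problem one speed vanishes, and damping comes from the spreading of characteristics at that point. This use of a sonic point appears in [MRRS] and, for roll waves, in Rodrigues–Zumbrun [RZ].

### 1.1. Structure of profiles

Given a radius $R$ and an amplitude $\mu>0$, we describe the flow behind the shock by $W=(q,v,\eta)$, a function of $y=r/R$, through
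$$
u=\mu v,\qquad p=\mu^2e^{\gamma q},\qquad \sqrt{\gamma p/\rho}=\mu c,\qquad c:=e^{\eta+(\gamma-1)q/2}.\tag{1.3}
$$
Set
$$
M(W)=\begin{pmatrix}v&1&0\\ c^2&v&0\\0&0&v\end{pmatrix},\qquad S(y,W)=\begin{pmatrix}mv/y\\0\\0\end{pmatrix},\qquad J(W)=\begin{pmatrix}2/\gamma\\ v\\1/\gamma\end{pmatrix}.
$$
The eigenvalues of $M$ are $v\pm c$ and $v$, with left eigenvectors $l_\pm=(c,\pm1,0)$ and $l_0=(0,0,1)$.

Guderley's flow has $\mu=U=R^{-\alpha}$, where $\alpha:=\lambda-1$, and $W=\bar W(y)$, where
$$
\bar A\bar W'+S(y,\bar W)+\alpha J(\bar W)=0,\qquad \bar A:=y+M(\bar W).\tag{1.4}
$$
The value $\bar W(1)$ is given by (1.2) with $U=\mu=1$ and $p_0=0$. Bars denote evaluation on the profile. The eigenvalues of $\bar A$ are $\bar a_0=y+\bar v$ and $\bar a_\pm=\bar a_0\pm\bar c$, and $\bar a_-(1)<0$. We assume:

**(H1)** $\alpha>0$, $\bar W\in C^\infty([1,\infty))$, and $\bar a_0>0$.

**(H2)** $\bar a_-$ has exactly one zero $y_s$, and $\bar a_-'(y_s)>0$.

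**(H3)** $y^\alpha\bar v$, $\log(y^\alpha\bar c)$ and $\bar q+(2\alpha/\gamma)\log y$ are smooth functions of $y^{-\lambda}\in[0,1]$.

Hypothesis (H3) says that the flow is smooth for $r>0$ up to the time of collapse.

**Proposition 1.1.** *For $m=1,2$ and $1<\gamma\le3$, the profiles of* [JLS] *satisfy (H1)–(H3).*

### 1.2. Spectral stability

Let $\bar Bw:=(dM(\bar W)w)\bar W'+(d_WS+\alpha\,dJ)w$. In a frame that follows both the position and the speed of the shock, the eigenvalue problem is
$$
\sigma w+\bar Aw'+\bar Bw+b\bar J=0,\qquad w(1)=0.\tag{1.5}
$$
The number $b$ is the perturbation of the logarithmic acceleration of the shock. The symmetries of (1.1) produce no eigenvalues in this frame. Our spectral condition is:

**($\mathcal D$)** For some integer $k_1$, problem (1.5) has no nonzero solution $(w,b)\in C^{k_1}([1,y_s];\mathbb C^3)\times\mathbb C$ with $\operatorname{Re}\sigma\ge0$.

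**Theorem 1.2.** *There is $\gamma_0>1$ such that, for $m=1,2$ and $1<\gamma<\gamma_0$, there is a Guderley profile satisfying (H1)–(H3) and ($\mathcal D$).*

The profile in Theorem 1.2 is constructed in Appendix A2, independently of [JLS].

### 1.3. Nonlinear stability

We take $R=\mu=1$ at $t=0$. Data $(W_0,p_0)$ are *admissible* if $p_0\ge0$, $W_0\in C^\infty([1,Y])$, and $W_0$ satisfies (1.2), for some $U$ near $1$, together with the usual compatibility conditions of every order at the shock (see Lemma 2.1). Adding to $W_0$ a smooth function that vanishes near $y=1$ preserves admissibility.

**Theorem 1.3.** *Assume (H1)–(H3), and fix $Y$ sufficiently large. There are integers $K\ge3$ and $N\ge0$, smooth functions $\psi_1,\dots,\psi_N$ vanishing near $y=1$, and constants $C,\theta,E_*>0$ with the following property.*

*Let $(W_0,p_0)$ be admissible, with*
$$E_0:=\|W_0-\bar W\|_{H^K(1,Y)}+p_0\le E_*.$$
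*Then for some $\beta\in\mathbb R^N$ with $|\beta|\le CE_0$, the data $(W_0+\sum\beta_i\psi_i,\,p_0)$ generate a solution of (1.1)–(1.2) in $\{0\le t<T,\ r\le Y/2\}$ that is smooth apart from one converging shock. It extends smoothly to $t=T$ for $r>0$. There is $\mu_\infty$ with $|T-1/\lambda|+|\mu_\infty-1|\le CE_0$ such that*
$$
R(t)=\big(\lambda\mu_\infty(T-t)\big)^{1/\lambda}\big(1+O(E_0(T-t)^{\theta/\lambda})\big),\tag{1.6}
$$
*and the flow, written in the variables (1.3) with $\mu=\mu_\infty R^{-\alpha}$, satisfies*
$$
\|W(t)-\bar W\|_{H^K(1,Y)}\le CE_0R(t)^\theta.\tag{1.7}
$$
*If ($\mathcal D$) holds, then $N=0$.*

**Corollary 1.4.** *Let $m=1,2$, $1<\gamma\le3$ and $p_0>0$. There are bounded, piecewise smooth data in a ball, with density and pressure bounded away from zero, for which a shock converges into gas at rest at pressure $p_0$ and reaches the center in finite time. Behind the shock, $|u|\asymp R^{-\alpha}$ and $p\asymp R^{-2\alpha}$.*

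**Corollary 1.5.** *For $1<\gamma<\gamma_0$, the profile of Theorem 1.2 is nonlinearly asymptotically stable: (1.6)–(1.7) hold for all admissible data with $E_0\le E_*$.*

**Remark 1.6.** We do not compute $\gamma_0$, and we do not prove ($\mathcal D$) for $\gamma=7/5$ or $5/3$. For those values, Corollary 1.4 is unconditional, while full stability is reduced to the ODE condition ($\mathcal D$). Throughout, the gas ahead of the shock is uniform and the perturbations are radial. Nonradial perturbations are expected to grow [GBB].

**Plan of the paper.** Section 2 sets up the tracked equations. Section 3 proves the high-frequency estimate, and Section 4 uses it to decompose the linearized solution operator. Section 5 proves Theorem 1.2 by pointwise bounds on the resolvent equation. Section 6 proves Theorem 1.3 and its corollaries. The facts about profiles are proved in the appendices.

## Section 2. The tracked equations

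Fix $Y>y_s$, and write $\|\cdot\|_k$ for the norm of $H^k(1,Y)$. Use $s=-\log R$ as time. Put $h=U/\mu$ and $\varepsilon=p_0/\mu^2$, and define the amplitude by
$$
\frac{d}{ds}\log\mu=\alpha+h-1,\qquad \mu(0)=1.\tag{2.1}
$$
Since $\partial_t=(U/R)(\partial_s+y\partial_y)$, system (1.1) becomes
$$
W_s+AW_y+h^{-1}S+(\alpha+h-1)J=0,\qquad \varepsilon_s=-2(\alpha+h-1)\varepsilon,\tag{2.2}
$$
where $A:=y+h^{-1}M(W)$ has eigenvalues $a_-<a_0<a_+$. Physical time is recovered from $dt/ds=e^{-s}/(h\mu)$.

The jump conditions take the form $W(s,1)=\Gamma(h,\varepsilon)$. Here $\Gamma$ is smooth near $(1,0)$, with $\Gamma(1,0)=\bar W(1)$ and $\Gamma_h(1,0)=\bar J(1)$. The $v$-component determines $h$ as a smooth function of $(v(s,1),\varepsilon)$. Substituting this in the other two components gives a boundary condition
$$
\Psi_0(W(s,1),\varepsilon)=0\in\mathbb R^2,\qquad \ker\partial_W\Psi_0=\operatorname{span}\Gamma_h.\tag{2.3}
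$$
At $y=1$ we have $a_-<0<a_0<a_+$, and the Lopatinski condition holds:
$$
\bar l_-\bar J(1)=2\bar c(1)/\gamma-\bar v(1)>0.\tag{2.4}
$$
At $y=Y$ all speeds are positive, so no condition is imposed there.

Put $w=W-\bar W$, and let $\mathbf j_kw=(w,\dots,\partial_y^kw)|_{y=1}$ be its jet at the shock. Linearizing at $(W,h,\varepsilon)=(\bar W,1,0)$ and using (1.4), we obtain $w_s=Lw$ and $\mathfrak Bw(1)=0$, where
$$
Lw:=-\bar Aw'-\bar Bw-\ell w(1)\,(y\bar W'+\lambda\bar J).\tag{2.5}
$$
Here $\mathfrak B=\partial_W\Psi_0(\bar W(1),0)$, and $\ell w(1)$ is the linearization of $h-1$. Thus $\ker\mathfrak B=\operatorname{span}\bar J(1)$ and $\ell\bar J(1)=1$. Note that
$$
(L^jw)(1)=(-\bar A(1))^j\partial_y^jw(1)+\text{a linear function of }\mathbf j_{j-1}w.\tag{2.6}
$$
Hence the quantities $\mathfrak B(L^jw)(1)$ and $\ell(L^jw)(1)$, $0\le j\le k$, form a system of coordinates for $\mathbf j_kw$.

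**Lemma 2.1.** *The compatibility condition of order $j\ge1$ has the form*
$$
\Psi_j(\mathbf j_jw,\varepsilon):=\partial_W\Psi_0\,(-A)^j\partial_y^jw(1)+\Theta_j(\mathbf j_{j-1}w,\varepsilon)=0.\tag{2.7}
$$
*The function $\Theta_j$ is smooth, is polynomial in the derivatives of $w$, and vanishes at the origin. The linearization of $\Psi_j$ in $w$ is $\mathfrak B(L^jw)(1)$. For each $K$ and all small $p_0$, there are admissible data with $\|W_0-\bar W\|_K\le C_Kp_0$.*

**Proof.** By (2.2) and induction, $\partial_s^jW$ equals $(-A)^j\partial_y^jW$ plus a polynomial in the derivatives of $W$ of orders $1,\dots,j-1$, taken at $y$ and at $1$. The coefficients are smooth in $(y,W,W(s,1),\varepsilon)$. Differentiating (2.3) $j$ times therefore gives (2.7). The assertions at the origin follow because $\bar W$ is a steady solution.

The leading matrix in (2.7) has rank two. Starting from $W_0(1)=\Gamma(1,p_0)$, we can thus solve successively for derivatives $\partial_y^jw(1)$ of size at most $C_jp_0$. Realize this jet by Borel's construction. Cut off the terms of degree greater than $K$ so close to $y=1$ that their total $H^K$ norm is at most $p_0$. ∎

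We use the classical local theory of one-dimensional shock fronts ([LY]; see also [BS]) in the following form. Under (2.4), admissible data with $\|w\|_{C^1}+\varepsilon$ small generate a unique smooth solution of (2.2)–(2.3). It depends continuously on smooth finite-dimensional families of admissible data, and continues as long as $\|w\|_{C^1}+\varepsilon$ stays small. The linearized problem has a global smooth solution for all smooth data that are compatible to every order. This theory requires only the endpoints of the interval to be noncharacteristic.

## Section 3. High frequency estimates

**Proposition 3.1.** *There is $k_0\ge3$ such that, for each $k\ge k_0$, there is a functional $\mathcal E_k(w)\asymp\|w\|_k^2$ satisfying*
$$
\frac{d}{ds}\mathcal E_k\le-4\mathcal E_k+C\big(\|w\|_0^2+\varepsilon^2\big)\tag{3.1}
$$
*along smooth solutions of (2.2)–(2.3), as long as $\|w\|_k+\varepsilon$ is small. For the linearized problem, (3.1) holds with $\varepsilon=0$ and with $\mathcal E_k$ a quadratic form, without any smallness assumption.*

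**Proof.** Write $w^{(k)}=\partial_y^kw$. Let $\mathcal R$ denote any term with
$$\|\mathcal R\|_0\le C(\|w\|_{k-1}+\|w\|_k^2+\varepsilon).$$
Subtract (1.4) from (2.2) and differentiate $k$ times. Since $h$ is independent of $y$ and $|h-1|\le C(\|w\|_1+\varepsilon)$, Moser's inequalities give
$$
w^{(k)}_s+Aw^{(k)}_y+(k\bar A'+\bar B)w^{(k)}=\mathcal R.
$$

*Diagonalization.* Let $\bar r_i$ be the right eigenvectors dual to $\bar l_i$. Define row vectors
$$
n_j=\bar l_j(k\bar A'+\bar B)-\bar a_j\bar l_j',\qquad g_j=\sum_{i\ne j}\frac{n_j\bar r_i}{\bar a_j-\bar a_i}\,\bar l_i.
$$
Both $\|W_s\|_{L^\infty}$ and $\|A-\bar A\|_{C^1}$ are $O(\|w\|_k+\varepsilon)$. Therefore
$$
\begin{aligned}
(\partial_s+a_j\partial_y)\big(l_j(W)w^{(k)}\big)&=-n_jw^{(k)}+\mathcal R,\\
(\partial_s+a_j\partial_y)\big(g_jw^{(k-1)}\big)&=g_j(\bar a_j-\bar A)w^{(k)}+\mathcal R.
\end{aligned}
$$
By the choice of $g_j$, we have $g_j(\bar a_j-\bar A)-n_j=-(n_j\bar r_j)\bar l_j$. Also $\bar l_j\bar A'\bar r_j=\bar a_j'$. So the variables $z_j:=l_j(W)w^{(k)}+g_jw^{(k-1)}$ satisfy the scalar equations
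$$
(\partial_s+a_j\partial_y)z_j+(k\bar a_j'+d_j)z_j=\mathcal R,\tag{3.2}
$$
where $d_j=\bar l_j\bar B\bar r_j-\bar a_j\bar l_j'\bar r_j$ does not depend on $k$.

*Weights.* By (H2), we may fix $k_0\ge3$ with
$$(2k_0-1)\bar a_-'(y_s)+2d_-(y_s)>8.$$
For $k\ge k_0$, set
$$
\Omega_-=e^{-\Lambda(y-y_s)^2},\qquad \Omega_0=\Omega_+=\nu e^{-\Lambda y}.
$$
We claim that for $\Lambda$ large,
$$
(\bar a_j\Omega_j)'-2(k\bar a_j'+d_j)\Omega_j\le-7\Omega_j\quad\text{on }[1,Y].
$$
For $j=0,+$ this follows from $\bar a_j>0$. For $j=-$ it holds near $y_s$ by the choice of $k_0$, and elsewhere because $(y-y_s)\bar a_->0$.

Multiply (3.2) by $2\Omega_jz_j$ and integrate. The boundary terms at $Y$ have a favorable sign. For small $\|w\|_k+\varepsilon$, we obtain
$$
\frac d{ds}\sum_j\int\Omega_jz_j^2\le-5\sum_j\int\Omega_jz_j^2+\sum_ja_j\Omega_jz_j^2\Big|_{y=1}+C\|\mathcal R\|_0^2.\tag{3.3}
$$

*The shock.* By (2.3) and (2.7), there is a number $\vartheta$ such that
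$$A^kw^{(k)}(1)=\vartheta\,\Gamma_h+O(|\mathbf j_{k-1}w|+\varepsilon).$$
Apply $l_-$ and use (2.4) to bound $\vartheta$. Then apply $l_0$ and $l_+$. This gives
$$
|z_0(1)|+|z_+(1)|\le C\big(|z_-(1)|+|\mathbf j_{k-1}w|+\varepsilon\big).
$$
Since $a_-<0$ at $y=1$, we can choose $\nu$ so small that the boundary term in (3.3) is at most $C(|\mathbf j_{k-1}w|^2+\varepsilon^2)$.

*Conclusion.* Put $\mathcal E_k=\sum_j\int\Omega_jz_j^2+C_1\|w\|_0^2$. For every $\kappa>0$,
$$
\|w\|_{k-1}^2+|\mathbf j_{k-1}w|^2\le\kappa\|w\|_k^2+C_\kappa\|w\|_0^2.
$$
This shows first that $\mathcal E_k\asymp\|w\|_k^2$ for $C_1$ large. Together with (3.3) and the bound $\frac d{ds}\|w\|_0^2\le C\|w\|_0(\|w\|_1+\varepsilon)$, it then gives (3.1).

In the linear case, repeat the calculation with $\bar l_j$, $\bar a_j$ and (2.6). The terms $\|w\|_k^2$ and $\varepsilon$ are then absent from $\mathcal R$. ∎

**Remark 3.2.** The correction $g_j$ is the physical-space form of the first-order diagonalization in [MZ, Section 4]. The weights $\Omega_j$ have very different sizes, so off-diagonal terms left in (3.2) could not be absorbed by this argument.

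## Section 4. The linearized solution operator

Fix $k\ge k_0$, and let
$$
\mathcal H_k=\{w\in H^k(1,Y):\ \mathfrak B(L^jw)(1)=0\ \text{ for }0\le j<k\},\qquad \mathcal H_\infty=\bigcap_k\mathcal H_k.
$$
We complexify these spaces when discussing spectra. Let $\mathcal C_0\subset\mathcal H_\infty$ consist of the smooth functions that vanish near $y=1$. Its closure in $H^k$ is $\{\mathbf j_{k-1}w=0\}$.

By (2.6) and Borel's lemma, each $w\in\mathcal H_k$ has the same $(k-1)$-jet as some element of $\mathcal H_\infty$. Hence $\mathcal H_\infty$ is dense in $\mathcal H_k$. By Proposition 3.1, the linearized flow extends from $\mathcal H_\infty$ to a $C^0$ semigroup $e^{Ls}$ on $\mathcal H_k$. The invariant subspace $\mathcal H_\infty$ is a core for its generator, whose domain contains $\mathcal H_{k+1}$.

**Proposition 4.1.** *The spectrum of $L$ in $\{\operatorname{Re}\sigma\ge0\}$ consists of finitely many eigenvalues, of finite total multiplicity $N$. If $P$ is their spectral projection, then for some $\theta>0$,*
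$$
\|e^{Ls}(I-P)\|_{\mathcal H_k\to\mathcal H_k}\le Ce^{-2\theta s}.\tag{4.1}
$$

**Proof.** Give $\mathcal H_k$ the inner product $\langle\cdot,\cdot\rangle_*$ of the quadratic form $\mathcal E_k$. Then (3.1) reads
$$\operatorname{Re}\langle Lw,w\rangle_*\le-2\|w\|_*^2+C\|w\|_0^2.$$
Define $\mathcal K$ by $\langle\mathcal Kw,\tilde w\rangle_*=C\langle w,\tilde w\rangle_{L^2}$. It is compact by Rellich's theorem. The semigroup generated by $L-\mathcal K$ has norm at most $e^{-2s}$, and
$$
e^{Ls}=e^{(L-\mathcal K)s}+\int_0^se^{L(s-\tau)}\mathcal Ke^{(L-\mathcal K)\tau}\,d\tau.
$$
The integral is compact, so $e^{Ls}$ is quasi-compact. The assertions are the spectral decomposition theorem for quasi-compact semigroups [EN, Section V.3]. ∎

The next lemma shows that the exceptional modes can be adjusted without disturbing compatibility at the shock.

**Lemma 4.2.** $P\mathcal C_0=\operatorname{Range}P$.

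**Proof.** Since $L\mathcal C_0\subset\mathcal C_0$, the space $P\mathcal C_0$ is $L$-invariant. Suppose it is a proper subspace of $\operatorname{Range}P$. Its annihilator then contains an eigenvector of the transpose of $L$. This gives a bounded functional $\varphi\ne0$ on $\mathcal H_k$ that vanishes on $\mathcal C_0$ and satisfies $\varphi L=\sigma\varphi$.

Such a functional depends only on $\mathbf j_{k-1}w$. By (2.6),
$$\varphi(w)=\sum_{j<k}c_j\,\ell(L^jw)(1)$$
for some constants $c_j$. On $\mathcal H_\infty$, the numbers $\ell(L^jw)(1)$, $0\le j\le k$, take arbitrary values. Thus $\varphi L=\sigma\varphi$ forces the polynomial identity $(z-\sigma)\sum c_jz^j=0$. Hence $\varphi=0$, a contradiction. ∎

**Lemma 4.3.** *If ($\mathcal D$) holds and $k$ is sufficiently large, then $N=0$.*

**Proof.** For each constant $h>0$, the function $(\bar q+\frac2\gamma\log h,\ h\bar v,\ \bar\eta+\frac1\gamma\log h)$ solves
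$$(y+h^{-1}M)W'+h^{-1}S+\alpha J=0.$$
Differentiating at $h=1$ gives $\bar A\bar J'+\bar B\bar J=-y\bar W'-\alpha\bar J$.

Let $w\in\mathcal H_k$ satisfy $Lw=\sigma w$ with $\operatorname{Re}\sigma\ge0$, and set $h_1=\ell w(1)$. By the last identity and (2.5), the function $w-h_1\bar J$ solves (1.5) with $b=(\sigma+1)h_1$. If $k>k_1$, condition ($\mathcal D$) gives $h_1=0$ and $w=0$ on $[1,y_s]$.

On $(y_s,Y]$ all speeds are positive. Put $F=\sum_j\bar a_j|\bar l_jw|^2$. The equation $\sigma w+\bar Aw'+\bar Bw=0$ gives
$$
F'\le C|w|^2\le C_2F/(y-y_s),
$$
with $C_2$ independent of $\sigma$ and $k$. Thus $(y-y_s)^{-C_2}F$ is nonincreasing. On the other hand, $w\in C^{k-1}$ vanishes to the left of $y_s$, so $F=O((y-y_s)^{2k-2})$. For $2k-2>C_2$, it follows that $F\equiv0$. ∎

## Section 5. Pointwise resolvent bounds for $\gamma$ near one

Let
$$\delta=\bar c(1)=\frac{\sqrt{2\gamma(\gamma-1)}}{\gamma+1},$$
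so that $\gamma=1+2\delta^2+O(\delta^4)$. The sonic point will lie at distance of order $\delta$ from the shock. Accordingly, set
$$
x=\frac{\log y}{\delta},\qquad \xi=\frac{y+\bar v}{\delta y},\qquad \zeta=\frac{\bar c}{\delta y},\qquad \hat\alpha=\frac\alpha\delta.\tag{5.1}
$$
In this section primes denote $d/dx$, $x_s$ is the sonic point, and all constants are independent of $\delta$ and $\sigma$.

**Lemma 5.1.** *For small $\delta$ there is a profile satisfying (H1)–(H3), with $x_s\asymp1$, for which the following hold on $[0,x_s]$.*

*(i) $|\hat\alpha-m|+|\zeta-1|\le C\delta|\log\delta|$, $\ \xi\asymp\delta+x$, and $\zeta-\xi\asymp x_s-x$.*

*(ii) $|\xi'|+|\xi''|+|\bar q'|+|\bar q''|\le C$, $\ |\zeta'|+|\bar\eta'|\le C\delta/\xi$, and $|\zeta''|+|\bar\eta''|\le C\delta/\xi^2$.*

*(iii) The function $\Delta:=\xi'-1-\zeta\bar q'$ satisfies $|\Delta|+|\Delta'|\le C\delta|\log\delta|/\xi$.*

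This is proved in Appendix A2. Part (iii) expresses that the acoustic mode running toward the shock decouples as $\gamma\to1$. Neglecting this coupling is the basis of the formal Chester–Chisnell–Whitham rule [Wh].

**Proof of Theorem 1.2.** We verify ($\mathcal D$) with $k_1=2$. Let $(w,b)$ solve (1.5), with $\operatorname{Re}\sigma\ge0$. Write
$$w=(Q,\ \delta y\Phi,\ H),\qquad b=\delta\hat b,\qquad \Xi=H+\tfrac{\gamma-1}2Q.$$
Then $Q=\Phi=H=0$ at $x=0$, and
$$
\begin{aligned}
&\sigma Q+\xi Q'+\Phi'+\big(\bar q'+(m+1)\delta\big)\Phi+2\delta\hat b/\gamma=0,\\
&\sigma\Phi+\xi\Phi'+\zeta^2Q'+(\xi'-1+2\delta\xi+\delta\hat\alpha)\Phi+2\zeta^2\bar q'\,\Xi-(1-\delta\xi)\hat b=0,\\
&\sigma H+\xi H'+\bar\eta'\Phi+\delta\hat b/\gamma=0.
\end{aligned}
$$
Put $w_\pm=\zeta Q\pm\Phi$ and $w_0=H$. For this proof, let $a_\pm=\xi\pm\zeta$ and $a_0=\xi$. The system becomes
$$
\sigma w_j+a_jw_j'=f_j,\tag{5.2}
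$$
where
$$
\begin{aligned}
f_0&=-\bar\eta'\Phi-\delta\hat b/\gamma,\\
f_\pm&=a_\pm\zeta'Q-\kappa_\pm\Phi\mp2\zeta^2\bar q'\,\Xi-\big(2\delta\zeta/\gamma\mp(1-\delta\xi)\big)\hat b,\\
\kappa_\pm&=\zeta\bar q'\pm(\xi'-1)+\delta\big((m+1)\zeta\pm(2\xi+\hat\alpha)\big).
\end{aligned}
$$

*Kernel bounds.* Differentiating (5.2), we find that $G_j=a_jw_j'$ satisfies
$$G_j'+(\sigma/a_j)G_j=f_j'.$$
The kernel $\exp(-\int_z^x\sigma/a_j)$ of this equation has modulus at most one in the direction of propagation. That direction is $x>z$ for $j=0,+$, and $x<z$ for $j=-$. Moreover, $G_-(x_s)=0$ because $w_-'$ is bounded. Therefore
$$
|G_j(x)|\le|G_j(0)|+\int_0^x|f_j'|\quad(j=0,+),\qquad |G_-(x)|\le\int_x^{x_s}|f_-'|.\tag{5.3}
$$
These bounds are uniform in $\sigma$, so low and high frequencies are treated together.

Let
$$
n=\sup|w_+'|+\sup|w_-'|+|\hat b|,\qquad \varpi(x)=\delta^{1/4}x^{-1/2}.
$$
Then $|Q'|+|\Phi'|\le Cn$ and $|Q|+|\Phi|\le Cnx\le Cn\xi$. Since $\xi\ge C^{-1}\sqrt{\delta x}$, we also have $\delta|\log\delta|/\xi\le C\varpi$.

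*The entropy mode.* We have $|G_0(0)|=\delta|\hat b|/\gamma$ and, by Lemma 5.1(ii), $|f_0'|\le Cn\delta/\xi$. Thus (5.3) gives $|\xi H'|\le Cn\delta|\log\delta|$. It follows that
$$
|\Xi|+|\Xi'|\le Cn\varpi.\tag{5.4}
$$

*The sonic mode.* Lemma 5.1 gives $|(a_\pm\zeta'Q)'|\le Cn\delta/\xi$ and $|\kappa_-|+|\kappa_-'|\le C\varpi$. The coefficient of $\hat b$ in $f_\pm$ has derivative $O(\delta)$. With (5.4), this yields $|f_-'|\le Cn\varpi$. Since $|a_-|\asymp x_s-x$, (5.3) implies
$$
|w_-'(x)|\le\frac{Cn}{x_s-x}\int_x^{x_s}\varpi\le C\delta^{1/4}n.\tag{5.5}
$$

*The shock.* At $x=0$, (5.2) reduces to $a_\pm w_\pm'(0)=\pm(1+O(\delta))\hat b$. Hence, by (5.5),
$$|\hat b|+|w_+'(0)|\le C\delta^{1/4}n.$$

*The outgoing mode.* The functions $\kappa_+$ and $\kappa_+'$ are bounded, so $|f_+'|\le C(|\Phi|+|\Phi'|)+Cn\varpi$. Let $n_+(x)=\sup_{[0,x]}|w_+'|$. Using $2\Phi=w_+-w_-$, together with (5.3) and (5.5), we obtain
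$$
n_+(x)\le C\delta^{1/4}n+C\int_0^xn_+.
$$
Gronwall's inequality gives $n_+(x_s)\le C\delta^{1/4}n$.

Altogether, $n\le C\delta^{1/4}n$. For small $\delta$ this forces $n=0$, and then $H=0$ by (5.4). ∎

## Section 6. Stability

We now prove Theorem 1.3. Fix $Y$ as specified in Section 6.3. Fix $k\ge k_0$, large enough for Lemma 4.3 if ($\mathcal D$) holds, and set $K=k+2$. Decrease $\theta$ in (4.1) so that $\theta\le\min(1,\alpha/2)$.

### 6.1. Reduced equations

For a smooth solution with $\|w\|_K+\varepsilon$ small, we have
$$
w_s=Lw+\mathcal N,\qquad \|\mathcal N\|_{K-1}\le C(\|w\|_K^2+\varepsilon).
$$
The function $w$ satisfies the nonlinear compatibility conditions, so it need not belong to $\mathcal H_k$. Its defects $e_j:=\mathfrak B(L^jw)(1)$ obey
$$
|e_j|\le C(\|w\|_K^2+\varepsilon),\qquad 0\le j\le k+1,
$$
by Lemma 2.1 and Taylor's theorem. The same bound holds for
$$\partial_se_j=e_{j+1}+\mathfrak B(L^j\mathcal N)(1),\qquad 0\le j\le k.$$

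By (2.6), there are smooth $3\times2$ matrices $\chi_j(y)$ with $\mathfrak B(L^i\chi_j)(1)=\delta_{ij}I$ for $0\le i,j\le k$. Then
$$w^\natural:=w-\sum_{j\le k}\chi_je_j$$
belongs to $\mathcal H_{k+1}$, and
$$
w^\natural_s=Lw^\natural+F,\qquad \|F\|_k+\|w-w^\natural\|_k\le C(\|w\|_K^2+\varepsilon).\tag{6.1}
$$
Here $F=\mathcal N+\sum_j(L\chi_j\,e_j-\chi_j\partial_se_j)$. It lies in $\mathcal H_k$ because $w^\natural_s$ and $Lw^\natural$ do. Thus Duhamel's formula applies to (6.1).

### 6.2. The inner region

By Lemma 4.2, choose real $\psi_1,\dots,\psi_N\in\mathcal C_0$ whose projections form a basis of the real space $\operatorname{Range}P$. The eigenvalues of $L$ on this space have nonnegative real parts. We may therefore give it an inner product for which $\langle L\omega,\omega\rangle\ge-\frac\theta2|\omega|^2$. Put $\omega(s)=Pw^\natural(s)$.

We may assume $E_0>0$. Let $E=M_0E_0$, with $M_0\ge1$ to be chosen. Adding $\sum\beta_i\psi_i$ to the data does not change the defects $e_j$. So each $\omega_0$ with $|\omega_0|\le E$ equals $\omega(0)$ for exactly one $\beta$, and $|\beta|+\|w(0)\|_K\le CE$.

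Consider the corresponding solution for as long as
$$
|\omega(s)|\le Ee^{-\theta s},\qquad \|w(s)\|_K\le C_*Ee^{-\theta s}.\tag{6.2}
$$

*The second bound is never attained.* For small $E$ we have $\alpha+h-1\ge\alpha/2$, so $\varepsilon\le E_0e^{-2\theta s}$. Consequently
$$
\|F\|_k+\|w-w^\natural\|_k\le C(C_*^2E^2+E_0)e^{-2\theta s}.\tag{6.3}
$$
Apply Duhamel's formula and (4.1) to $(I-P)w^\natural$, and use the first bound in (6.2) for $Pw^\natural$. This gives
$$\|w(s)\|_0\le C(E+C_*^2E^2)e^{-\theta s}.$$
Proposition 3.1 at order $K$ then yields
$$
\|w(s)\|_K\le C_0(E+C_*^2E^2)e^{-\theta s},
$$
with $C_0$ independent of $C_*$ and $M_0$. Take $C_*=3C_0$ and $C_*^2E\le1$. The second inequality in (6.2) is then strict. By the local theory, the solution continues for as long as the first holds. If $N=0$, it follows that (6.2) holds for all $s$.

*Choice of $\beta$.* For $N>0$ we use a shooting argument, as in [MRRS]. At a time when $|\omega|=Ee^{-\theta s}$, (6.1) and (6.3) give
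$$
\frac12\frac d{ds}|e^{\theta s}\omega|^2\ge\frac\theta2E^2-CE\Big(C_*^2E^2+\frac E{M_0}\Big)>0,
$$
provided that $M_0$ is large and then $E_*$ is small.

Suppose that every $\omega_0$ in the closed ball of radius $E$ had a finite exit time $s_*$ from (6.2). By this transversality, $s_*$ would be continuous in $\omega_0$ and zero on the boundary sphere. The map $\omega_0\mapsto e^{\theta s_*}\omega(s_*)$ would then retract the ball onto its boundary, contrary to Brouwer's theorem. Hence (6.2) holds for all $s\ge0$ for some $\beta$.

*Physical variables.* We now have $|h-1|\le CE_0e^{-\theta s}$. Put $\mu_\infty=\exp\int_0^\infty(h-1)\,ds$. By (2.1) and $dt/ds=e^{-s}/(h\mu)$, the collapse time $T$ is finite, and
$$
\mu=\mu_\infty e^{\alpha s}\big(1+O(E_0e^{-\theta s})\big),\qquad T-t=\frac{e^{-\lambda s}}{\lambda\mu_\infty}\big(1+O(E_0e^{-\theta s})\big).\tag{6.4}
$$
Together with (6.2), this proves (1.6) and (1.7). So far the solution is defined for $r\le YR(t)$.

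### 6.3. The outer region

By (H3), we can take $Y>\max(16,y_s)$ so large that Guderley's flow has characteristic speeds of modulus less than $1/2$ for $r\ge Y/8$ and $0\le t\le1/\lambda$. By (H3) and local existence, that flow is smooth, with positive density and pressure, in a trapezoid
$$
\mathcal T=\{0\le t\le t_1,\ \ Y/8+t\le r\le Y-t\},\qquad 1/\lambda<t_1<1.
$$
By continuous dependence, all smooth data sufficiently close to Guderley's in $H^K(Y/8,Y)$ also generate smooth solutions in $\mathcal T$.

Fix $s_1\ge0$, with corresponding radius $R_1$ and amplitude $\mu_1$. Apply the symmetry
$$
(t,r,u,p)\mapsto\big(\mu_1(t-t(s_1))/R_1,\ r/R_1,\ u/\mu_1,\ p/\mu_1^2\big).
$$
The rescaled data are $W(s_1,\cdot)$, which are $O(E_0)$-close to $\bar W$. By (6.4), the rescaled time remaining until $T$ is $1/\lambda+O(E_0)<t_1$. Both estimates are uniform in $s_1$. We thus obtain a smooth solution in each rescaled copy of $\mathcal T$.

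No characteristic enters through the sides of these trapezoids or through the curve $r=YR(t)$. By uniqueness in domains of determinacy, the solutions agree with one another, and with the inner solution, wherever they overlap. Finally, a point with $t\le T$, $r>0$ and $YR(t)\le r\le Y/2$ lies in the trapezoid for which $R_1=2r/Y$. This completes the proof of Theorem 1.3. ∎

**Proof of Corollaries 1.4 and 1.5.** For small $p_0>0$, Corollary 1.4 follows from Proposition 1.1 and Theorem 1.3, applied to the data of Lemma 2.1. The symmetry $(t,u,p)\mapsto(t/\kappa,\kappa u,\kappa^2p)$ then gives every $p_0>0$. Corollary 1.5 follows from Theorems 1.2 and 1.3. ∎

## Appendix A1. Structure of profiles

Put $X=1+\bar v/y$ and $Z=\bar c/y$, and let dots denote $d/d\log y$. Equation (1.4) becomes
$$
(Z^2-X^2)\dot X=G:=Z^2F_1-XF_2,\qquad (Z^2-X^2)\dot{\bar q}=F_2-XF_1,\tag{A.1}
$$
$$
\dot{\bar\eta}=-\frac\alpha{\gamma X},\qquad \frac{\dot Z}Z=-1+\dot{\bar\eta}+\frac{\gamma-1}2\dot{\bar q},\tag{A.2}
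$$
where
$$F_1=(1+m)(1-X)-2\alpha/\gamma,\qquad F_2=(X+\alpha)(1-X).$$

**Lemma A.1.** *If $(X,Z)\to(1,0)$ as $y\to\infty$, then (H3) holds.*

**Proof.** The planar system for $(X,Z)$ is analytic near $(1,0)$, with linearization $-\lambda I$. By Poincaré's linearization theorem, $X-1$ and $Z$ are analytic functions of $y^{-\lambda}$ that vanish at $0$. By (A.1)–(A.2), so are $\dot{\bar q}+2\alpha/\gamma$ and $\dot Z/Z+\lambda$. Integrating these two functions gives (H3). ∎

**Proof of Proposition 1.1.** In our variables, the existence theorem of [JLS] reads as follows. For $m=1,2$ and $1<\gamma\le3$, there are $\alpha>0$ and an analytic solution of (1.4) on $[1,\infty)$ for which $(X,Z)$ traces the graph of a decreasing function $Z(X)$, analytic for $X<1$, from the shock state to $(1,0)$.

This gives (H1), and Lemma A.1 gives (H3). The graph meets the line $Z=X$ at exactly one point, where $0<X<1$. There (A.1) forces $F_2=XF_1$, that is,
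$$
\alpha(1-X+2X/\gamma)=mX(1-X).\tag{A.3}
$$
In particular $\alpha<mX$. At this point,
$$
\partial_ZG=2F_2>0,\qquad \partial_XG=(2-m)X^2-2X+\alpha(2X-1).
$$
The last expression is negative. This is clear for $X\le1/2$, and for $X>1/2$ it is less than $(2+m)X(X-1)$.

Along the decreasing graph, both $G$ and $Z^2-X^2$ therefore have a simple zero with negative $X$-derivative. Hence $\dot X>0$ at and near the crossing, so the crossing occurs for a single value $y_s$. Since $\bar a_-=y(X-Z)$, we get $\bar a_-'(y_s)=\dot X(1-dZ/dX)>0$. This is (H2). ∎

## Appendix A2. Profiles for $\gamma$ near one

**Proof of Lemma 5.1.** In the variables (5.1), put
$$F=(1+m)(1-\delta\xi)-2\delta\hat\alpha/\gamma,\qquad g=(\xi+\hat\alpha)(1-\delta\xi).$$
Equations (A.1)–(A.2) become
$$
\xi'=\frac{\zeta^2F-\xi g}{\zeta^2-\xi^2},\qquad \bar q'=\frac{g-\xi F}{\zeta^2-\xi^2},\qquad \bar\eta'=-\frac{\delta\hat\alpha}{\gamma\xi},\qquad \frac{\zeta'}\zeta=-\delta+\bar\eta'+\frac{\gamma-1}2\bar q'.\tag{A.4}
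$$
The shock conditions are $\zeta(0)=1$ and $\xi(0)=\xi_0:=\sqrt{(\gamma-1)/2\gamma}\asymp\delta$. Near $\delta=0$, $\gamma$ is an analytic function of $\delta$. When $\delta=0$ and $\hat\alpha=m\zeta$, (A.4) reduces to
$$
\xi'=1+\frac{m\zeta}{\zeta+\xi},\qquad \bar q'=\frac m{\zeta+\xi},\qquad \zeta'=0,\qquad \Delta=0.\tag{A.5}
$$

*Passage through the sonic point.* Let $\xi_*$ be a parameter near $1$. In accordance with (A.3), set
$$
\hat\alpha=\frac{m\xi_*(1-\delta\xi_*)}{1-\delta\xi_*+2\delta\xi_*/\gamma}.
$$
Multiply the vector field $(\xi',\zeta')$ by $\zeta^2-\xi^2$. The resulting field is analytic for $\xi>0$ and has a rest point at $(\xi_*,\xi_*)$.

At $\delta=0$, the eigenvalues there are $-(2+m)\xi_*$ and $0$. The strong stable manifold is the line $\zeta=\xi_*$, on which the field is $(\xi_*-\xi)((1+m)\xi_*+\xi)\,\partial_\xi$. By the strong stable manifold theorem with parameters, it persists for small $\delta$ as a smooth graph over $1/2\le\xi\le2$. The graph depends smoothly on $(\xi_*,\delta)$, and $\zeta=\xi_*+O(\delta)$ in each $C^r$.

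On this graph, both numerators in (A.4) vanish at $\xi_*$, and the denominator has a simple zero there. Thus $\xi'$ and $\bar q'$ are smooth functions of $\xi$, and they are $O(\delta)$-close in each $C^r$ to the functions (A.5) with $\zeta=\xi_*$. In particular $\xi'>0$. We obtain a smooth solution that crosses $\zeta=\xi$ transversally.

*Connection to the shock.* Continue the graph backward over $\xi_0\le\xi\le1/2$. As long as $|\zeta-1|\le1/10$, the first two quotients in (A.4) are regular, $\xi'\asymp1$, and $|d\zeta/d\xi|\le C\delta/\xi$. The graph therefore reaches $\xi_0$, and
$$\zeta=\xi_*+O(\delta|\log\delta|)$$
throughout. Its value at $\xi_0$ is continuous in $\xi_*$. By the intermediate value theorem, that value equals $1$ for some $\xi_*=1+O(\delta|\log\delta|)$. We fix this choice and place $x=0$ at $\xi_0$. Integrating (A.4) from the shock values determines $\bar q$ and $\bar\eta$.

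*The estimates.* Part (i) follows from $\xi'\asymp1$ and the bounds on the graph. For $\xi\le1/2$, the quantities $\xi'$ and $\bar q'$ are smooth functions of $(\xi,\zeta,\hat\alpha,\delta)$. For $\xi\ge1/2$, they have the $C^r$ bounds found above. Part (ii) then follows by differentiating (A.4).

For $\xi\ge1/2$, we have $|\Delta|+|\Delta'|\le C\delta$ by (A.5). For $\xi\le1/2$, $\Delta$ is a smooth function of $(\xi,\zeta,\hat\alpha,\delta)$ that vanishes identically in $\xi$ when $\delta=0$ and $\hat\alpha=m\zeta$. Hence
$$|\Delta|+|\Delta'|\le C(\delta+|\hat\alpha-m\zeta|+|\zeta'|),$$
which gives (iii).

*Continuation to infinity.* At $\xi=2$ the orbit enters the region $2\le\xi\le2/\delta$, $0<\zeta\le11/10$. In this region, for small $\delta$, (A.4) gives
$$
\xi'=B(1-\delta\xi)+O(\delta\zeta^2),\qquad B:=\frac{\xi^2+\hat\alpha\xi-(1+m)\zeta^2}{\xi^2-\zeta^2}\in[1,C].
$$
It also gives $|\bar q'|\le C$, and hence $\zeta'/\zeta\le-\delta/2$. The region is therefore forward invariant, $\zeta\to0$, and $\delta\xi\to1$. There is no second sonic point, so (H1) and (H2) hold. Lemma A.1 gives (H3). ∎

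## References

[BS] S. Benzoni-Gavage and D. Serre, *Multidimensional hyperbolic partial differential equations*, Oxford University Press (2007).

[BK] K. V. Brushlinskii and Ya. M. Kazhdan, *On auto-models in the solution of certain problems of gas dynamics*, Russian Math. Surveys 18 (1963).

[BCG] T. Buckmaster, G. Cao-Labora and J. Gómez-Serrano, *Smooth imploding solutions for 3D compressible fluids*, Forum Math. Pi 13 (2025).

[CSV] G. Cialdea, S. Shkoller and V. Vicol, *Classical Euler flows generate a strong Guderley imploding shock wave*, preprint (2025).

[EN] K.-J. Engel and R. Nagel, *One-parameter semigroups for linear evolution equations*, Springer (2000).

[GBB] J. H. Gardner, D. L. Book and I. B. Bernstein, *Stability of imploding shocks in the CCW approximation*, J. Fluid Mech. 114 (1982).

[Gu] G. Guderley, *Starke kugelige und zylindrische Verdichtungsstöße in der Nähe des Kugelmittelpunktes bzw. der Zylinderachse*, Luftfahrtforschung 19 (1942).

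[JLS] J. Jang, J. Liu and M. Schrecker, *On self-similar converging shock waves*, Arch. Ration. Mech. Anal. 249 (2025).

[JT] H. K. Jenssen and C. Tsikkou, *Radially symmetric non-isentropic Euler flows: continuous blowup with positive pressure*, Phys. Fluids 35 (2023).

[La] R. B. Lazarus, *Self-similar solutions for converging shocks and collapsing cavities*, SIAM J. Numer. Anal. 18 (1981).

[LY] T.-T. Li and W.-C. Yu, *Boundary value problems for quasilinear hyperbolic systems*, Duke University Mathematics Series V (1985).

[MZ] C. Mascia and K. Zumbrun, *Pointwise Green's function bounds and stability of relaxation shocks*, Indiana Univ. Math. J. 51 (2002).

[MRRS] F. Merle, P. Raphaël, I. Rodnianski and J. Szeftel, *On the implosion of a compressible fluid I, II*, Ann. of Math. 196 (2022).

[Mo] C. S. Morawetz, *Contracting spherical shocks treated by a perturbation method*, thesis, New York University (1951).

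[RZ] L. M. Rodrigues and K. Zumbrun, *Linear damping estimates for periodic roll wave solutions of the inviscid Saint-Venant equations and related systems of hyperbolic balance laws*, arXiv:2504.12804.

[VG] M. Van Dyke and A. J. Guttmann, *The converging shock wave from a spherical or cylindrical piston*, J. Fluid Mech. 120 (1982).

[We] R. L. Welsh, *Imploding shocks and detonations*, J. Fluid Mech. 29 (1967).

[Wh] G. B. Whitham, *On the propagation of shock waves through regions of non-uniform area or flow*, J. Fluid Mech. 4 (1958).
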